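# Estimation of a mixing distribution with a smooth kernel: limit distribution theory and the lattice of atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the pointwise limit distribution of the nonparametric maximum likelihood estimator $\hat F_n$ of a mixing distribution in two families with smooth kernels: scale mixtures of gamma densities, which include the completely monotone densities, and normal location mixtures. The true mixing density $f_0$ is assumed to be positive and regular, with tails of polynomial type. Near any fixed point $t$, the atoms of $\hat F_n$ asymptotically form a lattice with a nonrandom spacing and a uniformly distributed shift. Consequently $\log n\,(\hat F_n(t)-F_0(t))$ converges in distribution to $\pi^2tf_0(t)U$ for exponential mixtures, and $\sqrt{\log n}\,(\hat F_n(t)-F_0(t))$ converges to $\pi f_0(t)U$ for normal mixtures, where $U$ is uniform on $(-1,1)$. Both models lead to the same Gaussian limit problem, which concerns analytic functions in a strip.

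## 1. Introduction

### 1.1. The inverse problem and its background

A density $g$ on $(0,\infty)$ is *completely monotone* if $(-1)^jg^{(j)}\ge0$ for all $j\ge 0$. Equivalently,
$$g(x)=\int_0^\infty\lambda e^{-\lambda x}\,dF(\lambda)\tag{1.1}$$
for a distribution function $F$. A density on $\mathbb R$ is a *normal location mixture* if
$$g(x)=\int\varphi(x-\theta)\,dF(\theta),\tag{1.2}$$
where $\varphi$ is the standard normal density. Given $n$ observations from such a density with $F=F_0$, let $\hat F_n$ maximize the likelihood over all $F$. This estimator (the MLE) is discrete and consistent; see Kiefer and Wolfowitz [10], Jewell [9] and Lindsay [12]. We ask for the limit law of $\hat F_n(t)-F_0(t)$, and for the size of the gap between the atoms $\tau_n^-\le t<\tau_n^+$ adjacent to $t$.

For $k$-monotone densities the kernel is a truncated power. When $k=1$ or $2$, the error and the gap have order $n^{-1/(2k+1)}$, and the limit laws are functionals of Brownian motion (Prakasa Rao [14]; Groeneboom, Jongbloed and Wellner [6]). Balabdaoui and Wellner [2] treated general $k$ under a conjecture on spline interpolation, which was later disproved for $k=3$ in [1]. One of their aims was to reach the case $k=\infty$, that is, model (1.1). In Section 5 of [2] they ask for its rates and limit laws, for the appropriate Gaussian version of the problem, and whether the problem is still local.

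We give the rate, the limit law and the Gaussian version for the inverse problem, without passing through finite $k$. Let $U$ be uniform on $(-1,1)$, and let $F_0$ have a density $f_0$ satisfying Assumption A below. In model (1.1), for every $t>0$,
$$\log n\,\big(\hat F_n(t)-F_0(t)\big)\xrightarrow{d}\pi^2\,t f_0(t)\,U,\qquad \log n\,(\tau_n^+-\tau_n^-)\xrightarrow{p}2\pi^2t.\tag{1.3}$$
In model (1.2), for every real $t$,
$$\sqrt{\log n}\,\big(\hat F_n(t)-F_0(t)\big)\xrightarrow{d}\pi f_0(t)\,U,\qquad \sqrt{\log n}\,(\tau_n^+-\tau_n^-)\xrightarrow{p}2\pi.\tag{1.4}$$

Earlier work on smooth kernels has followed three main lines.

(a) The mixed density is estimated at a nearly parametric rate (Ghosal and van der Vaart [5], Zhang [18]). Hundrieser and Manole [8] prove minimax optimality in Hellinger distance for normal mixtures. Lambert and Tierney [11] prove asymptotic normality of the fitted probabilities in Poisson mixtures.

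(b) For the mixing distribution, Soloff, Guntuboyina and Sen [15] give a Wasserstein bound of order $(\log n)^{-1/2}$ in model (1.2). Zhang and Volgushev [19] give faster bounds when $F_0$ has finite support and the parameter space is bounded.

(c) Polyanskiy and Wu [13] bound the total number of atoms by counting zeros of an analytic function. See Han, Shen and Wu [7] for higher dimensions.

We know of no earlier limit law for $\hat F_n(t)$, or for the gap, in either model when $F_0$ has a density.

### 1.2. The main difficulty: the position of the lattice

After a logarithmic transformation of (1.1), both models are deconvolution problems. The data determine the Fourier transform of $F_0$ up to a frequency $\Omega_n$, of order $\log n$ in (1.1) and $\sqrt{\log n}$ in (1.2). A lattice of spacing $2\pi/\Omega_n$ is the sparsest measure that agrees with Lebesgue measure below that frequency. Many other measures agree equally well, so bounds on the mixed density cannot show that the MLE selects a lattice. Nor can they locate it. The position of the lattice depends on the data over a distance $\ell_n$ that contains of the order of $\log n$ atoms.

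We therefore work on two scales. On the scale $\ell_n$, we remove a nonrandom oscillating factor from the Cauchy transform of $\hat F_n-F_0$ and from the gradient of the likelihood. What remains converges to the solution of a Gaussian problem that is invariant under translations and under multiplication by $e^{i\vartheta}$. On the scale $1/\Omega_n$, the first invariance rules out a defect of the lattice at $t$, and the second makes its shift uniform.

The scheme of proving tightness and identifying the limit by its optimality conditions comes from [6]. Our oscillating factor is a Szegő function, a device familiar from rational approximation of Markov functions; see Baratchart, Stahl and Wielonsky [3]. The passage from a positive measure to a bounded analytic function in Section 4.3 is the classical one used by Clark [4].

Section 2 describes the estimator and Section 3 states the results. The main proofs are in Section 4, and Section 5 addresses the question of locality. The empirical process estimates are in the Appendix.

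## 2. The estimator and its characterization

Let $X_1,\dots,X_n$ be i.i.d. with density $g_0=K*F_0$ and distribution $G_0$, and let $\mathbb G_n$ be their empirical distribution. We consider the kernels
$$\text{(G)}\quad K(x)=\exp(\alpha x-e^x)/\Gamma(\alpha),\quad \alpha>0,\qquad\qquad\text{(N)}\quad K=\varphi .$$
Case (G) describes the logarithm of a scale mixture of gamma variables. Model (1.1) corresponds to $\alpha=1$ and $\lambda=e^{-\theta}$. Scale mixtures of centered normal densities correspond to $\alpha=1/2$.

**Assumption A.** $F_0$ has a positive density $f_0$ on $\mathbb R$, and $\log f_0$ is Lipschitz. Moreover, for some $\varepsilon>0$:

- in case (G), $\int e^{\varepsilon|\theta|}dF_0(\theta)<\infty$;
- in case (N), $\int|\theta|^\varepsilon dF_0(\theta)<\infty$ and $f_0(\theta)\ge\varepsilon(1+|\theta|)^{-1/\varepsilon}$.

In the parametrization (1.1), this says that $\lambda f_0'(\lambda)/f_0(\lambda)$ is bounded and $\int(\lambda^\varepsilon+\lambda^{-\varepsilon})\,dF_0<\infty$. The beta prime, log-logistic and half-Cauchy laws are examples. In case (N), every Student law is allowed, including the Cauchy law.

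Put $L=\log n$, and define $\Omega=\Omega_n$, $\ell=\ell_n$ and $d=d_n$ by
$$\text{(G)}\quad \Omega=L/\pi,\ \ \ell=\pi/2,\ \ d=\log\Omega,\qquad\qquad\text{(N)}\quad\Omega=\ell=\sqrt L,\ \ d=0 .$$
The letters $c$ and $C$ denote positive constants that do not depend on $n$ and may change from line to line.

Write $\hat g_n=K*\hat F_n$. By Lindsay [12], an MLE exists and is characterized by
$$\Delta(\theta):=n-\sum_{i=1}^n\frac{K(X_i-\theta)}{\hat g_n(X_i)}\ \begin{cases}\ge0,&\theta\in\mathbb R,\\=0,&\theta\in\operatorname{supp}\hat F_n.\end{cases}\tag{2.1}$$
Since $\Delta$ is analytic and tends to $n$ at $\pm\infty$, the support is finite. Every atom is a zero of $\Delta$ of order at least two. We can also write
$$\Delta(\theta)=-\sqrt n\int K(x-\theta)\,d\rho(x),\qquad d\rho=\sqrt n\,\big(d\mathbb G_n/\hat g_n-dx\big).\tag{2.2}$$

For $v\in C^1(\mathbb R)$, put $\|v\|=\sup(|v|+|v'|)$ in case (G), and $\|v\|=\sup_x e^{|x|/L}(|v(x)|+|v'(x)|)$ in case (N). The following linearization is proved in the Appendix.

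**Proposition 2.1.** *Under Assumption A there are nonrandom functions $w=w_n:\mathbb R\to(0,1]$, numbers $\varepsilon_n\to0$ and events $E_n$ with $P(E_n)\to1$, with the following properties. We have $w(0)=1$, the function $\log w$ is $L^{-1}$-Lipschitz, and $w\equiv1$ in case* (G). *On $E_n$, with $d\nu=w\,d(\hat F_n-F_0)$,*
$$\int w\Delta\,dF_0\le L^C,\qquad\|K*\nu\|_1\le \frac{L^C}{\sqrt n},\qquad\big|\hat F_n(0)-F_0(0)-\nu((-\infty,0])\big|\le\frac{\varepsilon_n}\Omega .\tag{2.3}$$
*Also on $E_n$, for all $v$ with $\|v\|<\infty$,*
$$\Big|\int g_0v\,d\rho\Big|\le L^C\|v\|,\tag{2.4}$$
$$\Big|\sqrt n\!\int\! v\,d(\mathbb G_n-G_0)-\sqrt n\!\int\! v\,(K*\nu)\,dx-\!\int\! g_0v\,d\rho\Big|\le n^{-c}\|v\|+\varepsilon_n\Big(\int|v|^2g_0\Big)^{1/2}.\tag{2.5}$$

## 3. The limit distribution

### 3.1. The Gaussian problem and the main theorem

We write $z=x+iy$. For real $a$ and $\xi$, put
$$\chi_{a,\xi}(z)=e^{-(z-a)^2-i\xi(z-a)},\qquad\langle u\rangle(a,\xi)=\int\chi_{a,\xi}(z-i)\,u(z)\,dz .$$
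The integral is taken along $\mathbb R$ or, if $u$ is analytic with at most exponential growth in a horizontal strip, along any horizontal line in that strip.

Let $\mathcal Y$ be the separable Banach space of continuous complex functions on $\mathbb R^2$ that are $o((1+|a|+|\xi|)^6)$, with the corresponding weighted supremum norm. A pair $(b,p)$ of complex measurable functions on $\mathbb R$ is a *solution for* $Y\in\mathcal Y$ if:

1. $|b|\le1$ and $bp=|p|$ almost everywhere;
2. $e^{-|x|/4}p(x)$ is essentially bounded;
3. $Y(a,\xi)=\langle b\rangle(a,\xi)+\overline{\langle p\rangle(a,-\xi)}$ for all $a$ and $\xi$.

Formally, these are the optimality conditions for fitting $b(\cdot+i)$ to the data by least squares, where $b$ is analytic in a strip and $|b|\le1$ on $\mathbb R$. The function $p$ is the Lagrange multiplier.

Let $W=(W_1+iW_2)/\sqrt2$, where $W_1$ and $W_2$ are independent two-sided standard Brownian motions. Put $\mathbb Y(a,\xi)=\int\chi_{a,\xi}\,dW$.

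**Theorem 3.1.** *Almost surely there is exactly one solution $(b,p)$ for $\mathbb Y$. It is a stationary process with real analytic paths, and $|b|\equiv1$ on $\mathbb R$. Moreover, $p(0)\ne0$ almost surely, and $b(0)$ is uniformly distributed on the unit circle.*

Let $s$ be the $2\pi$-periodic sawtooth with $s(x)=\pi-x$ on $[0,2\pi)$. Given $t$, label the atoms of $\hat F_n$ as $\dots<\tau_{n,-1}\le t<\tau_{n,0}<\cdots$, and let $m_{n,j}$ be the mass at $\tau_{n,j}$. Let $\tau_n^+(\theta)$ be the first atom to the right of $\theta$.

**Theorem 3.2.** *Suppose that Assumption A holds, in case* (G) *or* (N). *Fix $t\in\mathbb R$, and let $\tau$ be uniform on $(0,2\pi)$.*

(i) *Jointly for finitely many $j\in\mathbb Z$ and $x\in\mathbb R$,*
$$\Omega(\tau_{n,j}-t)\xrightarrow{d}\tau+2\pi j,\qquad\Omega\, m_{n,j}\xrightarrow{p}2\pi f_0(t),$$
$$\Omega\,(\hat F_n-F_0)(t+x/\Omega)\xrightarrow{d}f_0(t)\,s(x-\tau).$$

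(ii) *Let $r_n=o(\ell_n)$. Uniformly over the atoms $\theta$ with $|\theta-t|\le r_n$,*
$$\Omega\,(\tau_n^+(\theta)-\theta)=2\pi+o_p(1),\qquad \Omega\,\hat F_n(\{\theta\})/f_0(\theta)=2\pi+o_p(1).$$
*For nonrandom $t_n$ with $|t_n-t|\le r_n$, there are constants $\vartheta_n$ such that $\Omega(\tau_n^+(t_n)-\tau_n^+(t))-\vartheta_n\xrightarrow{p}0$ modulo $2\pi$.*

Since $s(-\tau)$ is uniform on $(-\pi,\pi)$, part (i) gives (1.4). The substitution $\lambda=e^{-\theta}$ gives (1.3). In case (N) we have $\ell_n\to\infty$, so by part (ii) a single uniform variable positions all the atoms in any bounded interval.

**Corollary 3.1.** *Under the same assumptions,*
$$\frac{\hat F_n(t)-F_0(t)}{m_{n,0}}\xrightarrow{d}\frac U2,\qquad\frac{m_{n,0}}{\tau_{n,0}-\tau_{n,-1}}\xrightarrow{p}f_0(t).$$
*If $\tilde F_n$ interpolates linearly between the midpoints of the jumps of $\hat F_n$, then $\tilde F_n(t)-F_0(t)=o_p(1/\Omega)$.*

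*Proof.* The two limits are immediate. Theorem 3.2(i) also gives $\Omega(\tilde F_n-\hat F_n)(t)\to f_0(t)(\pi-\tau)$ in distribution, jointly with $\Omega(\hat F_n-F_0)(t)\to f_0(t)(\tau-\pi)$. The sum tends to zero. ∎

Thus $\hat F_n(t)\pm\beta\, m_{n,0}/2$ is a confidence interval with asymptotic coverage $\beta\in(0,1)$. It requires no tuning parameter.

### 3.2. Uniqueness and outline of the proofs

For $0\le y\le2$, the definition of $\langle u\rangle$ gives
$$|\langle u\rangle(a,\xi)|\le e^{1-(1-y)\xi}\int|u(x+iy)|\,e^{-(x-a)^2}dx .\tag{3.1}$$
At interior points of a strip of analyticity, Fourier inversion gives
$$u(a+iy)=\frac{e^{-(1-y)^2}}{2\pi}\int\langle u\rangle(a,\xi)\,e^{(1-y)\xi}\,d\xi .\tag{3.2}$$

**Lemma 3.1.** *Let $0<r\le2$. Suppose that $|u(x)|\le Ce^{|x|/4}$ on $\mathbb R$ and that $|\langle u\rangle(a,\xi)|\le Ce^{|a|/4+(r-1)\xi}$ for $\xi\le0$. Then $u$ is almost everywhere the boundary function of an analytic function in $0<y<r$. The extension is $O(e^{|x|/4})$ uniformly in $0<y\le r'$, for each $r'<r$.*

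*Proof.* The Fourier transform of $u_a(x)=u(x)e^{-(x-i-a)^2}$ has modulus $e^\xi|\langle u\rangle(a,\xi)|\le Ce^{|a|/4}\min(1,e^{r\xi})$. Inversion extends $u_a$ to $0<y<r$ and bounds it by $Ce^{|a|/4}$ on $y=r'$. In $0<y<r'$ the extension is the Poisson integral of its two boundary functions, so the same bound holds there. The resulting extension of $u$ does not depend on $a$, because it is determined by its boundary values. ∎

**Lemma 3.2.** *There is at most one solution for each $Y\in\mathcal Y$.*

*Proof.* Let $(b,p)$ and $(b',p')$ be solutions, and put $u=b-b'$ and $v=p-p'$. By condition 1,
$$\operatorname{Re}(uv)=|p|+|p'|-\operatorname{Re}(bp')-\operatorname{Re}(b'p)\ge0\quad\text{on }\mathbb R.$$
By condition 3, $\langle u\rangle(a,\xi)=-\overline{\langle v\rangle(a,-\xi)}$. In view of (3.1) with $y=0$, Lemma 3.1 applies to $u$ and $v$ with $r=2$. Then (3.2) gives $v(x+i)=-\overline{u(x+i)}$. By Cauchy's theorem,
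$$0\le\operatorname{Re}\int\frac{u(x)v(x)}{\cosh x}\,dx=-\int|u(x+i)|^2\,\frac{\cos1\,\cosh x}{|\cosh(x+i)|^2}\,dx .$$
Hence $u$ and $v$ vanish on the line $y=1$, and so they vanish identically. ∎

Section 4.1 constructs analytic functions $b_n$ and $p_n$ from the MLE. Sections 4.2 and 4.3 show that they nearly satisfy the conditions defining a solution. Section 4.4 uses Lemma 3.2 twice: with $Y=0$ to prove tightness, and with $Y=\mathbb Y$ to identify the limit. Section 4.5 shows that the atoms near $t$ form a lattice whose shift is determined by $e^{-i\tau}=b(0)$.

## 4. The gap problem and analytic functions in a strip

### 4.1. Rescaling

By translation we may take $t=0$. Put
$$N=\Omega\ell,\qquad A=(\log N)^2,\qquad y_n=(\log N)/N .$$
Thus $N=L/2$ in case (G) and $N=L$ in case (N). We write $\Lambda(x)$ for any bound of the form $N^Ce^{C|x|}$. A quantity is *negligible* if it is $O(\exp(-N^c))$; it remains so after multiplication by $e^{CA}$. The pathwise estimates in Sections 4.1–4.3 hold on $E_n$ for large $n$.

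Substitute $\theta=\ell x$ for the parameter and $X=d+\ell x$ for the observations. We keep the names $\nu$, $\Delta$, $\mathbb G_n$, $G_0$, define $\rho$ by (2.2) in the new variable, and put
$$K_n(x)=\ell K(d+\ell x),\qquad f(x)=\ell\,(wf_0)(\ell x),\qquad g(x)=\ell g_0(d+\ell x).$$
Then $\nu$ is a positive atomic measure minus $f\,dx$. Formulas (2.2)–(2.5) hold with $K_n$ and $g$ in place of $K$ and $g_0$. We may now read $\|v\|$ as $C\sup(|v|+|v'|)$ in case (G), and as $\sup e^{|x|}(|v|+|v'|)$ in case (N). By Assumption A,
$$f\le C\sqrt N,\qquad|\log f|+|\log g|\le C(\log N+|x|),\qquad|(\log f)'|+|(\log g)'|\le C\sqrt N.\tag{4.1}$$

We use the Fourier transform $\hat u(\omega)=\int u(x)e^{-i\omega x}dx$. Put $\kappa=\hat K_n(N)$ and $\mu(\zeta)=e^\zeta\hat K_n(N+\zeta)/\kappa$. Then
$$\begin{gathered}N^{-C}\le\sqrt n|\kappa|\le N^C,\qquad\sqrt n\,|\hat K_n(\omega)|\ge N^{-C}e^{(N-\omega)/2}\quad(0\le\omega\le N),\\ \mu(\zeta)=1+O(N^{-1/3})\quad(\zeta\in\mathbb C,\ |\zeta|\le N^{1/3}).\end{gathered}\tag{4.2}$$
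In case (N) this follows from $\hat K_n(\omega)=e^{-\omega^2/(2N)}$ and $\mu(\zeta)=e^{-\zeta^2/(2N)}$. In case (G), $\hat K_n(\omega)=e^{i\omega d/\ell}\Gamma(\alpha-i\omega/\ell)/\Gamma(\alpha)$. Stirling's formula then gives $|\hat K_n(\omega)|\asymp(1+|\omega|)^{\alpha-1/2}e^{-|\omega|}$ for real $\omega$, and $(\log\mu)'(\zeta)=O((1+|\zeta|)/N)$ for $|\zeta|\le N/2$.

Define
$$\mathcal C(z)=\frac1{2\pi i}\int\frac{d\nu(\theta)}{\theta-z}=\frac1{2\pi}\int_0^\infty\hat\nu(\omega)e^{i\omega z}d\omega\quad(y>0),\qquad dQ_n=\Delta f\,dx .$$
By (2.3), $Q_n(\mathbb R)\le N^C$. The function $2\operatorname{Re}\mathcal C$ is the Poisson integral of $\nu$. Since $f$ is Lipschitz, $\mathcal C$ is continuous up to $\mathbb R$ apart from simple poles at the atoms, and $2\operatorname{Re}\mathcal C=-f$ at all other real points. The zeros of $\Delta$ cancel the poles. Hence $\Phi_n=-\Delta\mathcal C$ is bounded and continuous in $0\le y\le1/2$, and
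$$2\operatorname{Re}\Phi_n=\Delta f\quad\text{on }\mathbb R.\tag{4.3}$$

**Lemma 4.1.** *For $1/N\le y\le1/2$, we have $|\mathcal C(z)|\le N^Ce^{-Ny}$ and $|\Delta(z)|\le\Lambda(x)e^{Ny}$. Also, $|\Delta(z)|\le n^C$ for $|y|\le1/2$.*

*Proof.* By (2.3) and (4.2), $|\hat\nu(\omega)|\le N^C\min(1,e^{(\omega-N)/2})$ for $\omega\ge0$. This gives the first bound. The last follows from (2.1), which implies $1/\hat g_n(X_i)\le Cn$.

For the second bound, apply (2.4) to $v=K_n(\cdot-z)/g$ with $y=1-1/N$. In case (N), $\|v\|\le\Lambda(x)e^{N/2}$. In case (G), $\|v\|\le\Lambda(x)$. This follows from
$$|K(x-i\sigma)|=(\cos\sigma)^{-\alpha}K(x+\log\cos\sigma),\qquad(1+e^x)K(x)\le Cg_0(x),$$
since $\log g_0$ is Lipschitz and $\cos\sigma\asymp1/N$ for $\sigma=\ell y$. In both cases (2.2) gives $|\Delta(z)|\le\Lambda(x)e^N$ on $y=1-1/N$.

Thus $\Delta(z)e^{iNz-(z-a)^2}$ has $L^1$ norm at most $\Lambda(a)$ on that line. The same is true on $\mathbb R$, by (4.1) and $Q_n(\mathbb R)\le N^C$. Now apply Cauchy's formula at $a+iy$. ∎

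Let $S$ be the zero-free analytic function in $0<y<1$ for which $\log|S|$ is the Poisson integral of the boundary data
$$|S(x)|=f(x),\qquad|S(x+i)|=\sqrt{g(x)}\big/(\sqrt n|\kappa|).$$
The logarithms of the data are Lipschitz, so $S$ is continuous in the closed strip. We normalize by $S(0)>0$. The function $S$ is nonrandom. By (4.1) and interior gradient estimates,
$$|S(z)|^{\pm1}\le\Lambda(x),\qquad|S'(z)/S(z)|\le C(\log N+|x|)\quad(1/16\le y\le1/2).\tag{4.4}$$
The harmonic function $\partial_x\log|S|$ is bounded by $C\sqrt N$, so $|(\log S)''|\le C\sqrt N/y$ for $y\le1/2$. Integrating twice, we get
$$S(z)/S(x_0)=1+O(N^{-1/5})\qquad(x_0\in[-A,A],\ |z-x_0|\le N^{-3/4},\ y\ge0).\tag{4.5}$$

Our normalized processes are
$$b_n(z)=\frac{\mathcal C(z)}{e^{iNz}S(z)},\qquad p_n(z)=-e^{iNz}S(z)\Delta(z).$$
They satisfy $b_np_n=\Phi_n$, and $|p_n|\,dx=dQ_n$ on $\mathbb R$. By Lemma 4.1,
$$|b_n(z)|+|p_n(z)|\le\Lambda(x)\qquad(1/N\le y\le1/2).\tag{4.6}$$

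### 4.2. The estimating equation

Put $T(z)=\sqrt n\,\kappa\,S(z+i)$ for $-1\le y\le0$, so that $|T|^2=g$ on $\mathbb R$. The formula $T(z)=g(z)/\overline{T(\bar z)}$ continues $T$ analytically to $|y|\le N^{-1/2}$, where $|T|\le\Lambda$. Define
$$\psi_{a,\xi}(x)=e^{-iNx}\chi_{a,\xi}(x)/T(x),\qquad\mathbb Y_n(a,\xi)=\sqrt n\int\psi_{a,\xi}\,d(\mathbb G_n-G_0).$$

**Lemma 4.2.** *$\mathbb Y_n$ converges in distribution to $\mathbb Y$ in $\mathcal Y$.*

*Proof.* For two test functions $\psi_1,\psi_2$ built from $\chi_1,\chi_2$, we have $\int\psi_1\bar\psi_2\,g=\int\chi_1\bar\chi_2$. The integrals $\int\psi_1g$ and $\int\psi_1\psi_2\,g$ are negligible, as we see by moving the contour to $y=-N^{-1/2}$. Also $\sup|\psi_1|\le N^C=o(\sqrt n)$. Lindeberg's theorem therefore gives finite-dimensional convergence.

The partial derivatives of $\mathbb Y_n$ of order at most three have second moments bounded by $C(1+|\xi|)^6$. Summing Sobolev's inequality over unit squares gives
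$$\sup_{a,\xi}\,(|\mathbb Y_n|+|\nabla\mathbb Y_n|)/(1+|a|+|\xi|)^5=O_p(1).$$
This implies tightness in $\mathcal Y$. ∎

Write $M(D)$ for the Fourier multiplier defined by $M(D)e^{i\zeta x}=M(\zeta)e^{i\zeta x}$.

**Lemma 4.3.** *Fix $\gamma>0$. Let $M$ be analytic on the union of the disc $|\zeta|\le N^{1/3}$ and the strip $|\operatorname{Im}\zeta|\le\gamma$. Suppose that $|M-1|\le N^{-1/4}$ on the disc and $|M(\zeta)|\le N^Ce^{|\zeta|/16}$ on the strip. Let $u(z)=\chi_{a,\xi}(z-i)S(z)^{\pm1}$, where $|a|,|\xi|\le A$. Then, on the line $y=1/4$,*
$$|M(D)u-u|\le CN^{-1/4}|u|+e^{-N^c}e^{-\gamma|x|}.$$

*Proof.* Let $P$ be the Taylor polynomial of $M$ at zero of degree $J=\lfloor N^{1/20}\rfloor$. The $j$th coefficient of $P-1$ has modulus at most $N^{-1/4-j/3}$. Hence $|M-P|\le2^{-J}$ for $|\zeta|\le N^{1/3}/2$, and $|P(\zeta)|\le Ne^{|\zeta|/16}$ everywhere.

Moving the line by $\pm i/8$ bounds the Fourier transform of $u(\cdot+i/4)$ by $e^{CA-|\zeta|/8}$ for $|\operatorname{Im}\zeta|\le\gamma$. Inversion along $\operatorname{Im}\zeta=\pm\gamma$ therefore gives $|(M-P)(D)u|\le e^{-N^c}e^{-\gamma|x|}$.

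If $|x|\le N^{1/10}$, then $|u'/u|\le CN^{1/10}$ near $z$, by (4.4). Cauchy's estimate on a circle of radius $N^{-1/10}$ gives $|u^{(j)}|\le Cj!\,N^{j/10}|u|$. Summing over $j\le J$, we get $|(P(D)-1)u|\le CN^{-1/4}|u|$.

If $|x|>N^{1/10}$, then $|u^{(j)}|\le j!\,8^je^{-x^2/2}$. Hence $|(P(D)-1)u|\le e^{-x^2/2}$, which is absorbed in the second error term. ∎

**Lemma 4.4.** *Uniformly for $|a|,|\xi|\le A$,*
$$\begin{aligned}&\big|\mathbb Y_n(a,\xi)-\langle b_n\rangle(a,\xi)-\overline{\langle p_n\rangle(a,-\xi)}\big|\\&\qquad\le o(1)+CN^{-1/4}\int\big(e^{-3\xi/4}|b_n|+e^{3\xi/4}|p_n|\big)(x+i/4)\,e^{-(x-a)^2}dx .\end{aligned}\tag{4.7}$$

*Proof.* Take $v=\psi=\psi_{a,\xi}$ in (2.5). Since $\|\psi\|\le e^{CA}$ and $\int|\psi|^2g$ is constant, the error in (2.5) is $o(1)$. We identify its second and third terms.

*The term containing $\nu$.* Put $u(z)=\chi_{a,\xi}(z-i)/S(z)$ and $\tilde u(\zeta)=\int u(z)e^{i\zeta z}dz$. Parseval's identity gives
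$$\sqrt n\int\psi\,(K_n*\nu)\,dx=\frac1{2\pi}\int\hat\nu(N+\zeta)\mu(\zeta)\tilde u(\zeta)\,d\zeta .$$
The range $\zeta<-N$ contributes a negligible amount. Indeed, $|\hat\nu(N+\zeta)\mu(\zeta)|\le N^Ce^\zeta$ by (2.3), and integration along $y=1/2$ gives $|\tilde u(\zeta)|\le e^{CA-\zeta/2}$. The remaining range contributes
$$\int_{y=1/4}e^{-iNz}\mathcal C(z)\,M(D)u(z)\,dz,\qquad M(\zeta)=\mu(-\zeta).$$
Lemma 4.3 applies with $\gamma=\alpha$ in case (G) and $\gamma=1$ in case (N). Replacing $M(D)u$ by $u$ gives $\langle b_n\rangle(a,\xi)$. By Lemma 4.1, the error is of the size allowed in (4.7).

*The term containing $\rho$.* Now put $u(z)=\chi_{a,-\xi}(z-i)S(z)$ and $u_1(x)=u(x+i)$. Then $g\bar\psi=\sqrt n\,\kappa\, e^{iNx}u_1$. Let $m$ be the entire function $\varphi*1_{[-N^{2/3},N^{2/3}]}$, and let $\gamma$ be a large constant.

The continuation of $T$ gives $|\hat u_1(\zeta)|\le e^{CA-|\zeta|/\sqrt N}$ for $|\operatorname{Im}\zeta|\le\gamma$. In this strip $m$ is bounded, and $1-m$ is negligible when $|\zeta|\le N^{2/3}/2$. Thus $u_1-m(D)u_1$ and its derivative are bounded by $e^{-N^c}e^{-\gamma|x|}$. By (2.4) and (4.1), replacing $u_1$ by $m(D)u_1$ changes $\int g\bar\psi\,d\rho$ by a negligible amount.

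Put $M=m/\mu$, and $V(z)=e^{iNz}M(D)u(z)$ on $y=1/4$. Taking Fourier transforms shows that
$$\int_{y=1/4}K_n(x'-z)V(z)\,dz=\kappa\, e^{iNx'}m(D)u_1(x'),\qquad x'\in\mathbb R .$$
By (2.2), it follows that $\int g\bar\psi\,d\rho=-\int_{y=1/4}V\Delta\,dz$, up to a negligible error.

The function $M$ is entire, since $1/\Gamma$ is entire. It satisfies the hypotheses of Lemma 4.3. On the disc this follows from (4.2) and $|1-m(\zeta)|\le e^{(\operatorname{Im}\zeta)^2/2}(1-m(\operatorname{Re}\zeta))$. On the strip, $|1/\mu|\le N^Ce^{|\zeta|/16}$ for $|\zeta|\le N/8$, and beyond that the Gaussian decay of $m$ dominates.

Replacing $M(D)u$ by $u$ now gives $\langle p_n\rangle(a,-\xi)$. The error is again as in (4.7), by Lemma 4.1, provided $\gamma$ exceeds the exponent in $\Lambda$. Taking complex conjugates completes the proof. ∎

### 4.3. Behavior near the real axis

Put $\delta=N^{-4/5}$ and $\eta=N^{-9/10}$. For $x_0\in[-A,A]$, define
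$$f_+=(1+N^{-1/4})f(x_0),\qquad\Theta=\frac{\mathcal C}{\mathcal C+f_+},\qquad\mathcal R=\{|x-x_0|\le\delta,\ 0<y\le\eta\}.$$

**Lemma 4.5.** *We have $|\Theta|\le1$ in $\mathcal R$. In the part of $\mathcal R$ where $|x-x_0|\le\delta/2$,*
$$\log|\Theta(z)|+Ny\le N^{-1/11}(1+Ny).\tag{4.8}$$
*If in addition $\operatorname{Re}\Phi_n(z)\ge y$ throughout $\mathcal R$, then in the same part*
$$\big|\log|\Theta(z)|+Ny\big|\le N^{-1/11}(1+Ny).\tag{4.9}$$

*Proof.* Consider a rectangle of height $\eta$ and a point at distance at least $\delta/2$ from its vertical sides. Harmonic measure at that point has density at most $C\eta^{-1}e^{-\delta/\eta}$ on those sides, which is negligible.

First take the rectangle $|x-x_0|<2\delta$, $0<y<\eta$. The harmonic function $2\operatorname{Re}\mathcal C$ is everywhere at least $-\sup f\ge-C\sqrt N$. It is negligible on the top, by Lemma 4.1. On the bottom its lower limit is at least $-f(x)=-f(x_0)(1+O(N^{-3/10}))$. Since $f(x_0)\ge e^{-CA}$, the minimum principle gives $2\operatorname{Re}\mathcal C\ge-f_+$ in $\mathcal R$. This is the inequality $|\Theta|\le1$.

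The function $V=\log|\Theta|+Ny$ is subharmonic in $\mathcal R$. It is at most $0$ on the bottom, at most $N\eta$ on the sides, and at most $CA$ on the top, by Lemma 4.1. Therefore $V\le CAy/\eta$ plus a negligible term when $|x-x_0|\le\delta/2$. This proves (4.8).

Under the additional hypothesis, $|\mathcal C|\ge y/|\Delta|$, so $V$ is harmonic. Lemma 4.1 gives $V\ge-CA$ on the top and $V\ge-CN+\log y$ on the sides. On the bottom, $\Theta=1$ at the atoms, and elsewhere
$$|\Theta|^{-2}=1+f_+(f_+-f)/|\mathcal C|^2=1+O(N^{-1/4}),$$
because $|\mathcal C|\ge f/2$. Integrating these bounds against harmonic measure proves (4.9). ∎

Since $\mathcal C=f_+\Theta/(1-\Theta)$, it follows from (4.5) and (4.8) that
$$|b_n(x_0+iy_n)|\le1+O(N^{-c})\qquad(|x_0|\le A).\tag{4.10}$$
When (4.9) holds, we have in fact $|b_n(x_0+iy_n)|=1+O(N^{-c})$.

The next lemma uses the fact that $\Delta$ is nonnegative and has almost no oscillation at the frequencies $2N,3N,\dots$. Let $\varphi_\delta$ be the centered normal density with variance $\delta^2$.

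**Lemma 4.6.** *Uniformly for $x,\lambda\in[-A,A]$,*
$$2\Big|\int p_n(\theta)e^{-i\lambda\theta}\varphi_\delta(x-\theta)\,d\theta\Big|\le(1+o(1))\,(Q_n*\varphi_\delta)(x)+o(1).$$

*Proof.* Put $\Delta_j=\int\Delta(\theta)e^{ijN\theta}\varphi_\delta(x-\theta)\,d\theta$. Moving the contour to height $\delta$ and using Lemma 4.1 gives $|\Delta_j|\le\Lambda(x)e^{-(j-1)N\delta}$. So $\sum_{j\ge2}|\Delta_j|$ is negligible.

Integrate $\Delta(\theta)\varphi_\delta(x-\theta)\ge0$ against the nonnegative function $1+2\sum_{j\ge1}r^j\cos j(N\theta+\vartheta)$. Letting $r\uparrow1$ and optimizing over $\vartheta$, we obtain
$$2|\Delta_1|\le\Delta_0+2\sum_{j\ge2}|\Delta_j|.$$
Multiply this by $|S(x)|=f(x)$. For $|\theta-x|\le N^{-3/4}$, both $S(\theta)e^{-i\lambda\theta}$ and $f(\theta)$ are constant up to a factor $1+o(1)$, by (4.5). The remaining $\theta$ contribute a negligible amount, by (4.1) and $Q_n(\mathbb R)\le N^C$. ∎

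### 4.4. Convergence to the Gaussian problem

By Lemma 4.2 and Skorokhod's theorem, we can realize the samples on one probability space so that, almost surely, $\mathbb Y_n\to\mathbb Y$ in $\mathcal Y$ and $E_n$ occurs for all large $n$. Fix such an outcome. From now on, constants may depend on it.

The estimates above are preserved by shifts of position and frequency. For real sequences $a_n=O(\log N)$ and $0\le\lambda_n=O(\log N)$, put
$$\tilde b_n(z)=e^{i\lambda_nz}b_n(a_n+z),\qquad\tilde p_n(z)=e^{-2\lambda_n-i\lambda_nz}p_n(a_n+z),$$
$$\tilde Q_n=e^{-2\lambda_n}Q_n(a_n+\cdot),\qquad\tilde{\mathbb Y}_n(a,\xi)=e^{-\lambda_n+i\lambda_na}\,\mathbb Y_n(a_n+a,\xi-\lambda_n).$$
Direct substitution shows that (4.6), (4.7), (4.10) and the case $\lambda=0$ of Lemma 4.6 hold for these objects, with $A/2$ in place of $A$. On $\mathbb R$ we still have $2\operatorname{Re}(\tilde b_n\tilde p_n)\,dx=|\tilde p_n|\,dx=d\tilde Q_n$.

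**Proposition 4.1.** *Suppose that, along a subsequence, $\tilde{\mathbb Y}_n\to Y$ in $\mathcal Y$ and*
$$\int e^{-(x-a)^2}d\tilde Q_n(x)\le Ce^{|a|/8}\qquad(a\in\mathbb R).\tag{4.11}$$
*Then there is a solution $(b,p)$ for $Y$. For some constant $\gamma$,*
$$|\tilde b_n(z)|\le Ce^{\gamma|x|}\quad(y_n\le y\le1/4),\qquad|\tilde p_n(z)|\le Ce^{\gamma|x|}/y\quad(0<y\le1/5).\tag{4.12}$$
*Along a further subsequence, $\tilde b_n$ and $\tilde p_n$ converge locally uniformly in $0<y<1/5$ to analytic extensions of $b$ and $p$, and $\tilde Q_n\to2|p|\,dx$ vaguely. The function $q=|p|$ is real analytic. Unless $q\equiv0$, the functions $b$ and $p$ are analytic across $\mathbb R$, and $|b|=1$ there.*

*Proof.* We omit the tildes.

*Step 1: bounds on one line.* Let $\gamma$ exceed the coefficient of $|x|$ in the exponent of (4.6) by at least one. Put
$$B_n=\sup_xe^{-\gamma|x|}(|b_n|+|p_n|)(x+i/4).$$
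If $B_n\ge1$, the supremum is attained at some $a$ with $|a|\le C\log N$. At this $a$,
$$|\langle b_n\rangle(a,\xi)|+|\langle p_n\rangle(a,\xi)|\le\begin{cases}Ce^{|a|/8}e^{-(1-y_n)\xi},&\xi\ge0,\\ Ce^{|a|/8}(1+|\xi|)^6+CN^{-1/4}B_ne^{\gamma|a|-3\xi/4},&-A/2\le\xi<0,\\ N^Ce^{-\xi/2},&\xi<-A/2.\end{cases}$$
The first bound is (3.1), used with (4.10) on $y=y_n$ for $b_n$ and with (4.11) on $y=0$ for $p_n$. The second follows from the first and from (4.7) at $\pm\xi$. The third is (3.1) and (4.6) on $y=1/2$.

Substituting these bounds in (3.2) with $y=1/4$ gives $B_n\le C+CAN^{-1/4}B_n+N^Ce^{-A/8}$. Hence $B_n\le C$.

*Step 2: subsequential limits.* Apply the three lines theorem to $b_n(z)e^{-(z-a)^2}$ between $y=y_n$ and $y=1/4$. Apply Cauchy's formula to $p_n(z)e^{-(z-a)^2}$ between $y=0$ and $y=1/4$. This proves (4.12).

Along a subsequence, $b_n\to b$ and $p_n\to p$ locally uniformly in $0<y<1/5$, while $Q_n\to Q$ and $p_n\,dx\to P$ vaguely on $\mathbb R$. The three lines estimate with (4.10), and Lemma 4.6, give
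$$|b(x+iy)|\le(Ce^{\gamma|x|})^{4y},\qquad2|P|\le Q .\tag{4.13}$$
Let $u$ be analytic on the closed strip $0\le y\le1/8$, with Gaussian decay. Passing to the limit in Cauchy's theorem gives $\int_{y=1/8}up\,dz=\int u\,dP$. If $u$ is also real on $\mathbb R$, the same argument gives
$$2\operatorname{Re}\int_{y=1/8}ubp\,dz=\int u\,dQ .\tag{4.14}$$

By (4.7), the analytic functions $b$ and $p$ satisfy condition 3 exactly. By (3.1), (4.11) and (4.13), both $\langle b\rangle$ and $\langle p\rangle$ are $O(e^{|a|/8-\xi})$ for $\xi\ge0$. Condition 3 then shows that both are $O(e^{|a|/8}(1+|\xi|)^6)$ for $\xi\le0$. By (3.2), $|bp|\le Ce^{|x|/4}$ on $y=1/8$.

*Step 3: boundary values.* For small $\sigma>0$,
$$\int_{y=1/8}u(z)b(z+i\sigma)p(z)\,dz=\int u(x)b(x+i\sigma)\,dP(x).$$
Let $\Pi$ be a vague limit point of the measures $b(\cdot+i\sigma)P$ as $\sigma\downarrow0$. Then $\int_{y=1/8}ubp\,dz=\int u\,d\Pi$. By (4.13), $|\Pi|\le Q/2$. By (4.14), applied to all translates of $e^{-z^2}$, $\operatorname{Re}\Pi=Q/2$. Hence $\Pi=Q/2$.

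Now take $u(z)=e^{-(z-a)^2-i\xi z}$. For $\xi\le0$, we find that the Fourier transform of $e^{-(x-a)^2}dQ$ is $O(e^{|a|/4-|\xi|/8})$. Since $Q$ is real, the same bound holds for $\xi\ge0$. Thus $dQ=2q\,dx$, where $q$ is analytic in $|y|<1/8$, equals $bp$ for $y>0$, and is $O(e^{|x|/4})$ on $\mathbb R$.

By (4.13), $P$ has a density of modulus at most $q$. Lemma 3.1 with $r=1/2$, together with (3.2), identifies this density as the boundary function of $p$. Again by (4.13), $b$ has a boundary function of modulus at most one. On $\mathbb R$ we therefore have $q=bp\le|p|\le q$ almost everywhere. So $(b,p)$ is a solution and $q=|p|$.

Finally, suppose that $q\not\equiv0$. Then $|b|=1$ and $bq=\bar p$ almost everywhere on $\mathbb R$. The function $bq$ above the axis and the function $\overline{p(\bar z)}$ below it are locally bounded and have equal boundary values, so they continue each other. Thus $b$ is meromorphic across $\mathbb R$. It has no real poles because $|b|=1$ there. Hence $b$ and $p=q/b$ are analytic across $\mathbb R$. ∎

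*Proof of Theorem 3.1.* Put $\bar Q_n(a)=\int e^{-(x-a)^2}dQ_n(x)$. We claim that $\sup_ae^{-|a|/8}\bar Q_n(a)$ is bounded in $n$.

Suppose that it tends to infinity along a subsequence. Let $a_n$ attain the supremum, and define $\lambda_n$ by $e^{2\lambda_n}=\bar Q_n(a_n)$. Then $\lambda_n\to\infty$ and $|a_n|\le16\lambda_n\le C\log N$. With these shifts, the integral in (4.11) is at most $e^{|a|/8}$, and it equals one at $a=0$. The norm of $\tilde{\mathbb Y}_n$ in $\mathcal Y$ is $O(\lambda_n^6e^{-\lambda_n})$, which tends to zero.

By Lemma 3.2, the only solution for $Y=0$ is $(0,0)$. Proposition 4.1 therefore gives $\tilde Q_n\to0$ vaguely along a further subsequence. In view of (4.11), this contradicts $\int e^{-x^2}d\tilde Q_n=1$. The claim follows.

Proposition 4.1 now applies with $a_n=\lambda_n=0$ and gives a solution $(b,p)$ for $\mathbb Y$. By Lemma 3.2 it is unique. Hence, along the whole sequence and in the sense of that proposition,
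$$b_n\to b,\qquad p_n\to p,\qquad Q_n\to2q\,dx .\tag{4.15}$$

The triples $(Y,b,p)$ satisfying conditions 1–3 form a Borel subset of $\mathcal Y\times(L^1_{\rm loc})^2$, and its projection to $\mathcal Y$ is injective. So the solution is a Borel function of $Y$. The solution for $Y(\cdot+a_0,\cdot)$ is $(b(\cdot+a_0),p(\cdot+a_0))$, and the solution for $e^{i\vartheta}Y$ is $(e^{i\vartheta}b,e^{-i\vartheta}p)$. Both transformations preserve the law of $\mathbb Y$. Thus $(b,p)$ is stationary, and the law of $b$ is rotation invariant.

If $q\equiv0$, then $\mathbb Y(0,\xi)=\langle b\rangle(0,\xi)\to0$ as $\xi\to\infty$. This has probability zero, because $\mathbb Y(0,j)$, $j\in\mathbb N$, is a nondegenerate stationary Gaussian sequence with correlations tending to zero. So almost surely $b$ and $p$ are analytic, $|b|=1$, and the zeros of $p$ are isolated. Stationarity and Fubini's theorem show that $p(0)\ne0$ almost surely. Rotation invariance makes $b(0)$ uniform on the circle. ∎

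### 4.5. The lattice

*Proof of Theorem 3.2.* Fix an outcome for which (4.12) and (4.15) hold and $q(0)>0$. Let $x_n\to0$ be any real sequence. We describe the MLE within a distance $O(1/N)$ of $x_n$.

*Step 1: the Cauchy transform has no zeros near the origin.* Choose $y_*\le1/8$ with $\pi/y_*>2\gamma$. Represent $\operatorname{Re}\Phi_n$ as a Poisson integral in the strip $0<y<y_*$, whose kernel decays like $e^{-\pi|x|/y_*}$. Let $|z|\le r\le y_*/2$.

By (4.12), the upper edge contributes at least $-Cy$. On the lower edge the data are nonnegative, by (4.3), and the kernel is at least $cy/r^2$ on $[-r,r]$. Thus
$$\operatorname{Re}\Phi_n(z)\ge y\,\big(c\,Q_n([-r,r])/r^2-C\big),$$
with $c$ and $C$ independent of $r$. The limit of $Q_n([-r,r])$ is asymptotic to $4q(0)r$ as $r\downarrow0$. We can therefore fix $r$ so that, for large $n$,
$$\operatorname{Re}\Phi_n(z)\ge y\qquad(|z|\le r,\ y>0).\tag{4.16}$$
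In particular, $b_n$ and $b$ have no zeros in this half-disc, and (4.9) holds for all $|x_0|\le r/2$.

*Step 2: the phase.* Let $V=\log|b_n|$ on the half-disc $\{|z-iy_n|<r/2,\ y>y_n\}$. This harmonic function is bounded above by $C$, is $O(N^{-c})$ on the diameter, and converges at $ir/4$. Write $V=V_1+V_2$, where $V_1$ and $V_2$ are the Poisson integrals over the diameter and over the arc.

We have $|V_1|\le CN^{-c}$. Hence $|\nabla V_1(x_n+iy)|\le CN^{-c}/y$ for $2y_n\le y\le r/10$.

Since $V\le C$ and $V_2(ir/4)$ is bounded, $|V|$ has a bounded integral over the arc against harmonic measure at $ir/4$. For points with $|z-iy_n|\le r/8$, the gradient of the Poisson kernel of the arc is at most a constant times the density of that measure. So $|\nabla V_2|\le C$ at those points.

Now $|b_n'/b_n|=|\nabla V|$. Integrating vertically gives
$$\Big|\log\frac{b_n(x_n+iy)}{b_n(x_n+2iy_n)}\Big|\le Cy+CN^{-c}\log N .$$
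Let $n\to\infty$ and then $y\downarrow0$. We conclude that $b_n(x_n+2iy_n)\to b(0)$.

*Step 3: the local Cauchy transform.* Define $\Theta$ with $x_0=x_n$, and put
$$\beta_n=b(0)\,e^{iNx_n}S(x_n)/f(x_n),\qquad\mathcal C^{\rm loc}_n(z)=\mathcal C(x_n+z/N)/f(x_n).$$
Then $|\beta_n|=1$. By (4.9), the function $e^{-iz}\Theta(x_n+z/N)$ has log-modulus $O(N^{-c})$ in the upper half-disc $|z|\le6\log N$. Its logarithmic derivative is therefore $O(N^{-c}/y)$ for $|z|\le3\log N$. At $z=2i\log N$ it equals $\beta_n+o(1)$, by Step 2 and (4.5). So it equals $\beta_n+o(1)$ locally uniformly in $y>0$.

Pass to a subsequence along which $\beta_n\to e^{-i\tau}$. If $x_n\equiv0$, then $\beta_n=b(0)$ and no subsequence is needed. Locally uniformly in $y>0$,
$$\mathcal C^{\rm loc}_n(z)\to\frac{e^{i(z-\tau)}}{1-e^{i(z-\tau)}}.\tag{4.17}$$
For bounded $x$ we also have
$$|\mathcal C_n^{\rm loc}(z)|\le Ce^{-y/2}\quad(1\le y\le N/2),\qquad|\mathcal C_n^{\rm loc}(z)|\le C/y\quad(0<y\le1).\tag{4.18}$$
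The first bound follows from (4.8) for $y\le N\eta$, and from Lemma 4.1 for larger $y$. The second follows from the Schwarz–Pick lemma, since $\operatorname{Re}\mathcal C_n^{\rm loc}>-1$ on half-discs whose radii tend to infinity.

*Step 4: the distribution function.* Put $\mathcal N(x)=\nu((-\infty,x])$, and let $\mathcal N_y$ be its Poisson integral at height $y$. Then $\partial_x\mathcal N_y=2\operatorname{Re}\mathcal C$ and $\partial_y\mathcal N_y=-2\operatorname{Im}\mathcal C$.

By (2.3), $K_n*\mathcal N$ is uniformly negligible, and hence so is $K_n*\mathcal N_{1/2}$. The derivative of $\mathcal N_{1/2}$ is uniformly negligible by Lemma 4.1, and $\int|x|K_n\le C\log N$. It follows that $\mathcal N_{1/2}$ is uniformly negligible. Therefore, away from the atoms,
$$M_n(x):=\frac{N\,\mathcal N(x_n+x/N)}{f(x_n)}=o(1)+2\int_0^{N/2}\operatorname{Im}\mathcal C_n^{\rm loc}(x+iy)\,dy .$$

Let $v$ be smooth with compact support. By (4.18), a second primitive of $\mathcal C_n^{\rm loc}$ is locally bounded up to the real axis, uniformly in $n$. Integrating by parts twice, we see that $\int v(x)\mathcal C_n^{\rm loc}(x+iy)\,dx$ is bounded for $0<y\le1$. Dominated convergence and (4.17) now give, in the sense of distributions,
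$$M_n(x)\to2\sum_{j\ge1}\frac{\sin j(x-\tau)}j=s(x-\tau).\tag{4.19}$$

Adding $\int_0^xf(x_n+\theta/N)\,d\theta/f(x_n)=x+o(1)$ to $M_n$ produces a nondecreasing function. So (4.19) holds pointwise outside $\tau+2\pi\mathbb Z$. Moreover, the atomic part of $dM_n$ converges vaguely to the measure with mass $2\pi$ at each point of $\tau+2\pi\mathbb Z$.

*Step 5: one atom at each lattice point.* It remains to exclude split atoms and additional atoms of small mass. Put
$$\Psi_n(z)=\frac{\Phi_n(x_n+z/N)}{|\Phi_n(x_n+i/N)|},\qquad \Delta^{\rm loc}_n(z)=\frac{f(x_n)\Delta(x_n+z/N)}{|\Phi_n(x_n+i/N)|}.$$
Then $\Delta_n^{\rm loc}=-\Psi_n/\mathcal C_n^{\rm loc}$ for $y>0$. On bounded subsets of the upper half-plane, (4.16) and the Schwarz–Pick lemma give $cy\le|\Psi_n|\le C/y$, while (4.9) shows that $1/\mathcal C_n^{\rm loc}$ is bounded.

By symmetry, $|\Delta_n^{\rm loc}|\le C/|y|$ on bounded sets. Since $\log|\Delta_n^{\rm loc}|$ is subharmonic and $\log(1/|y|)$ is locally integrable, the functions $\Delta_n^{\rm loc}$ are locally uniformly bounded. Every subsequential limit $\Delta^{\rm loc}$ is entire, and by (4.17) it satisfies
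$$|\Delta^{\rm loc}(z)|\ge cy\,|1-e^{i(z-\tau)}|$$
on bounded subsets of $y>0$. Its real zeros therefore have order at most two at lattice points, and at most one elsewhere.

Each atom is a zero of $\Delta_n^{\rm loc}$ of order at least two. By Hurwitz's theorem, there is eventually at most one atom near each lattice point, and none near any other point. By Step 4, there is exactly one near each lattice point. Its mass under $\nu$ is $(2\pi+o(1))f(x_n)/N$.

*Step 6: the original scale.* A displacement $x/N$ corresponds to a displacement $x/\Omega$ of $\theta$. Also $f(x_n)/N=(wf_0)(\ell x_n)/\Omega$, and $w\to1$ uniformly on $[-\ell,\ell]$.

Take $x_n\equiv0$. Steps 4 and 5 and the last bound in (2.3) give the convergences in (i), with $e^{-i\tau}=b(0)$. By Theorem 3.1, $\tau$ is uniform. In particular, any fixed $x$ lies outside $\tau+2\pi\mathbb Z$ almost surely.

The sequence $x_n\to0$ was arbitrary and could depend on the outcome. This gives the uniform assertions in (ii). For $x_n=t_n/\ell$, we have $\exp\{-i\Omega(\tau_n^+(t_n)-t_n)\}=\beta_n+o(1)$, and $\beta_n/b(0)$ is nonrandom. This gives the last assertion. ∎

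## 5. Conclusions and open questions

For monotone and convex densities, the rescaled gaps remain random in the limit. For the smooth kernels treated here they become deterministic, and only the position of the lattice is random. The leading error of $\hat F_n(t)$ is a discretization error, which is why linear interpolation removes it.

The limits (1.3) and (1.4) involve $F_0$ only through $f_0(t)$. Nevertheless, the nonlocality suspected in [2] for smooth kernels does occur: in the normal model, no assumption confined to a bounded neighborhood of $t$ can replace Assumption A. This follows from a moment comparison of the kind used by Wu and Yang [17].

**Proposition 5.1.** *In case* (N), *if $F_0$ has a bounded density and compact support, then $\sup|\hat F_n-F_0|=O_p(\log L/L)$.*

*Proof.* Let $F_0$ be supported in $[-B,B]$. With probability tending to one, the Hellinger distance between $\hat g_n$ and $g_0$ is at most $L^C/\sqrt n$ (Zhang [18]). The atoms lie in the range of the data, and so with probability tending to one they lie in $[-2\sqrt L,2\sqrt L]$.

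For standard normal $Z$, the Hermite polynomials satisfy $E\,\mathrm{He}_j(\theta+Z)=\theta^j$ and $E\,\mathrm{He}_j(\theta+Z)^2\le(|\theta|+\sqrt j)^{2j}$. Let $J\sim L/(4\log L)$ be even. By the Cauchy–Schwarz inequality, the first $J$ moments of $\hat F_n$ and $F_0$ differ by at most $n^{-1/4}$. Their characteristic functions therefore differ by at most
$$n^{-1/4}(e^{|\omega|}-1)+(2B^J+1)|\omega|^J/J!.$$
Esseen's smoothing inequality on $|\omega|\le cJ$ gives $\sup|\hat F_n-F_0|\le C/J$. ∎

Start with a Cauchy law, keep its density on an arbitrarily long interval around $t$, and spread the remaining mass over a bounded set outside that interval. The error at $t$ changes from the exact order $(\log n)^{-1/2}$ to a smaller order.

Assumption A excludes normal and other light-tailed mixing laws in model (1.2), and gamma and log-normal mixing laws in model (1.1). We have not determined the limit behavior in these cases. When the support of $F_0$ has an endpoint, we expect an additional boundary condition to break the rotation invariance, so that only subsequential limits may exist. We also give no rate of convergence to the uniform law. Our error terms are only powers of $1/\log n$, so the finite-sample accuracy of Corollary 3.1 needs separate study.

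## Appendix: Proof of Proposition 2.1

We work in the original scale. Put $h=\hat g_n-g_0$, $J_j=[j,j+1)$ and $G_j=G_0(J_j)$, and let
$$h_j=\sup\{|h(z)|:\operatorname{dist}(z,J_j)\le L^{-2}\}.$$
Since $\log g_0$ is Lipschitz, $g_0\asymp G_j$ on $J_j$ and $|g_0'|\le Cg_0$.

The function $h$ is analytic and bounded by a constant in $|y|\le1$. On a fixed complex neighborhood of $J_j$, it is therefore within $n^{-11}$ of a polynomial of degree $CL$, namely a partial sum of its Chebyshev series. The Nikolskii and Bernstein–Walsh inequalities for this polynomial, followed by Cauchy's estimate, give
$$h_j\le CL^2\int_{J_j}|h|+n^{-10},\qquad\sup_{J_j}|h^{(r)}|\le r!\,L^{2r}h_j .\tag{A.1}$$

Apply Bernstein's exponential inequality to the intervals of a grid of $G_0$-mesh $1/n$, take a union bound, and integrate by parts. With probability tending to one, for all $j$ with $nG_j\ge1$ and all $v\in C^1$,
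$$\Big|\int_{J_j}v\,d(\mathbb G_n-G_0)\Big|\le L^2\sqrt{G_j/n}\,\sup_{J_j}(|v|+|v'|).\tag{A.2}$$
For each of the finitely many nonrandom tail sets $B$ used below, we may also assume that $\mathbb G_n(B)\le LG_0(B)$, by Markov's inequality. These requirements define $E_n$. Finally, $\Delta(j)\ge0$ implies
$$\int_{J_j}d\mathbb G_n/\hat g_n\le C\qquad(j\in\mathbb Z).\tag{A.3}$$

*Step 1: a global bound.* Following the usual argument for convex models (see van de Geer [16]), put $v=h/(\hat g_n+g_0)$. Let $H^2=\int vh$ and $H_j^2=\int_{J_j}vh$. Since $h/\hat g_n\le2v$ and $2\int vg_0=-H^2$, we have
$$\frac1n\int\Delta\,dF_0+H^2=\int\frac h{\hat g_n}\,d\mathbb G_n+H^2\le2\int v\,d(\mathbb G_n-G_0).$$
The Cauchy–Schwarz inequality gives
$$\int_{J_j}|h|\le2H_j\sqrt{G_j}+H_j^2 .\tag{A.4}$$
Also $|v|+|v'|\le C(|h|+|h'|)/g_0$. By (A.1) and (A.2), an interval with $nG_j\ge L^{14}$ therefore contributes at most $C(L^6H_j/\sqrt n+H_j^2/L+n^{-9})$.

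Use this bound for $|j|\le D$, where $D\ge1$, and use $|v|\le1$ on all remaining intervals. We obtain
$$\frac1n\int\Delta\,dF_0+H^2\le L^C\big(D/n+G_0(\{|x|\ge D\})\big).$$

In case (G), take $D=L^2$. The right side is at most $L^C/n$, and (2.3) follows because $\|h\|_1\le\sqrt2H$. Let $I$ be the union of the $J_j$ with $G_j\ge n^{-3/4}$.

In case (N), take $D=\sqrt n$. Then $H^2\le n^{-c_0}$ for some $c_0\in(0,1)$. Let $I$ be the union of the $J_j$ with $G_j\ge n^{-c_0/2}$. By the lower bound on $f_0$, the set $I$ contains $[-n^c,n^c]$.

In both cases, (A.1) and (A.4) give
$$|h|+|h'|\le n^{-c}g_0\quad\text{on }I.\tag{A.5}$$

*Step 2: localization in case* (N). Put $R=L^{21}$, $w_*=\varphi*e^{-|\cdot|}$, $w(\theta)=w_*(\theta/R)/w_*(0)$ and $\tilde w=\varphi*w$. Then $w\asymp\tilde w\asymp e^{-|x|/R}$, the function $\log w$ is $R^{-1}$-Lipschitz, and $|\tilde w(x+iy)|\le e^{y^2/(2R^2)}\tilde w(x)$. Cauchy's estimate with radius $R\sqrt r$ gives $|\tilde w^{(r)}|\le(C/R)^r\sqrt{r!}\,\tilde w$.

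Expanding $w$ in Hermite polynomials centered at $x$ yields
$$\varphi(x-\theta)w(\theta)=\sum_{r\ge0}\frac{\varphi^{(r)}(x-\theta)\,\tilde w^{(r)}(x)}{r!},\qquad\text{so that}\qquad u:=\varphi*\nu=\sum_{r\ge0}\frac{h^{(r)}\tilde w^{(r)}}{r!}.$$
Use (A.1) for $r\le L$, and $|h^{(r)}|\le2\sqrt{r!}$ for larger $r$. On $J_j$ we get
$$|u-\tilde wh|\le Cw(j)\big(L^2h_j/R+n^{-10}\big),\qquad|u'|\le Cw(j)\big(L^2h_j+n^{-10}\big).\tag{A.6}$$

Since $\Delta$ vanishes on the support of $\hat F_n$,
$$\frac1n\int w\Delta\,dF_0+\int\frac{uh}{\hat g_n}\,dx=\int\frac u{\hat g_n}\,d(\mathbb G_n-G_0).$$
More precisely, we use this identity in the form
$$\frac1n\int w\Delta\,dF_0+\int_I\frac{uh}{\hat g_n}\,dx=\int_I\frac u{\hat g_n}\,d(\mathbb G_n-G_0)+\int_{I^c}u\,\Big(\frac{d\mathbb G_n}{\hat g_n}-dx\Big),$$
in which every integral is finite. The last term is $O(n^{-5})$, by (A.3) and $|u|\le Cw$.

Put $\mathcal E=\sum_{J_j\subset I}w(j)G_j^{-1}\int_{J_j}h^2$. By (A.1), $\sum_{J_j\subset I}w(j)h_j^2/G_j\le CL^4\mathcal E+n^{-15}$. Then (A.2), (A.5) and (A.6) give
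$$\frac1n\int w\Delta\,dF_0+(c-CL^6/R)\,\mathcal E\le CL^6\sqrt{R\mathcal E/n}+Cn^{-5}.$$
Hence $\int w\Delta\,dF_0+n\mathcal E\le CL^{12}R$. By the Cauchy–Schwarz inequality and (A.6), $\|u\|_1+\int w|h|\le L^C/\sqrt n$. Since $|\tilde w-1|\le CL^2/R$ on $[-L^2,L^2]$, we also have
$$n\int_{|x|\le L^2}(u-h)^2/g_0\le CL^{20}/R\to0 .\tag{A.7}$$

For the last bound in (2.3), put $v(\theta)=(1-w(\theta))1\{\theta\le0\}$. This function is bounded by one and is $R^{-1}$-Lipschitz. Therefore
$$\Big|\int v\,d(\hat F_n-F_0)\Big|\le2\sup|v-\varphi*v|+\Big|\int vh\Big|\le C/R+\sqrt2H=o(1/\Omega).$$

*Step 3: linearization.* In both cases we now have $\int w|h|\le L^C/\sqrt n$. Every $v$ with $\|v\|<\infty$ satisfies $|v|\le\|v\|w$ and $\sum_j\sqrt{G_j}\sup_{J_j}(|v|+|v'|)\le L^C\|v\|$. Furthermore,
$$\int_{I^c}w\,\big(d\mathbb G_n+dG_0+g_0\,d\mathbb G_n/\hat g_n+|h|\,dx\big)\le n^{-2/3}.\tag{A.8}$$
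In case (N), this follows from (A.3) and the decay of $w$. In case (G), it follows from (A.3), (A.4) and the exponential tails of $G_0$, which give $G_0(I^c)\le CLn^{-3/4}$.

By (A.2) and (A.8), $|\sqrt n\int v\,(d\mathbb G_n-\hat g_n\,dx)|\le L^C\|v\|$. Next,
$$\sqrt n\int v\,(d\mathbb G_n-\hat g_n\,dx)-\int g_0v\,d\rho=\sqrt n\int\frac{vh}{\hat g_n}\,(d\mathbb G_n-\hat g_n\,dx).$$
On $I$, the preceding estimate applies to the right side with an extra factor $n^{-c}$, by (A.5). On $I^c$ we use (A.8). So the right side is $O(n^{-c}\|v\|)$.

This proves (2.4), and it proves (2.5) with $h$ in place of $K*\nu$. In case (G) these two functions coincide. In case (N) we pass from $h$ to $K*\nu$ by (A.7) and the Cauchy–Schwarz inequality on $[-L^2,L^2]$, and by the bound $|v|\le\|v\|/n$ outside that interval. ∎

## References

[1] Balabdaoui, F., Foucart, S. and Wellner, J. A. (2013). On the Hermite spline conjecture and its connection to $k$-monotone densities. arXiv:1301.3190.

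[2] Balabdaoui, F. and Wellner, J. A. (2007). Estimation of a $k$-monotone density: limit distribution theory and the spline connection. *Ann. Statist.* **35** 2536–2564.

[3] Baratchart, L., Stahl, H. and Wielonsky, F. (2001). Asymptotic error estimates for $L^2$ best rational approximants to Markov functions. *J. Approx. Theory* **108** 53–96.

[4] Clark, D. N. (1972). One dimensional perturbations of restricted shifts. *J. Analyse Math.* **25** 169–191.

[5] Ghosal, S. and van der Vaart, A. W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. *Ann. Statist.* **29** 1233–1263.

[6] Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001). Estimation of a convex function: characterizations and asymptotic theory. *Ann. Statist.* **29** 1653–1698.

[7] Han, Y., Shen, Y. and Wu, Y. (2026). Self-regularization and structural adaptation of NPMLE for Gaussian mixture models in all dimensions. arXiv:2610.40566.

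[8] Hundrieser, S. and Manole, T. (2026). Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109.

[9] Jewell, N. P. (1982). Mixtures of exponential distributions. *Ann. Statist.* **10** 479–484.

[10] Kiefer, J. and Wolfowitz, J. (1956). Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. *Ann. Math. Statist.* **27** 887–906.

[11] Lambert, D. and Tierney, L. (1984). Asymptotic properties of maximum likelihood estimates in the mixed Poisson model. *Ann. Statist.* **12** 1388–1399.

[12] Lindsay, B. G. (1983). The geometry of mixture likelihoods: a general theory. *Ann. Statist.* **11** 86–94.

[13] Polyanskiy, Y. and Wu, Y. (2020). Self-regularizing property of nonparametric maximum likelihood estimator in mixture models. arXiv:2008.08244.

[14] Prakasa Rao, B. L. S. (1969). Estimation of a unimodal density. *Sankhyā Ser. A* **31** 23–36.

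[15] Soloff, J. A., Guntuboyina, A. and Sen, B. (2025). Multivariate, heteroscedastic empirical Bayes via nonparametric maximum likelihood. *J. R. Stat. Soc. Ser. B* **87** 1–32.

[16] van de Geer, S. (1996). Rates of convergence for the maximum likelihood estimator in mixture models. *J. Nonparametr. Statist.* **6** 293–310.

[17] Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. *Ann. Statist.* **48** 1981–2007.

[18] Zhang, C.-H. (2009). Generalized maximum likelihood estimation of normal mixture densities. *Statist. Sinica* **19** 1297–1318.

[19] Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.
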